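\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{problem}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\ep}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
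\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}
\title[Undecidability of thermal transitions]{Undecidability of state transitions under thermal operations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Between states that commute with the Hamiltonian, the transitions allowed by thermal operations are described by a majorization order. We resolve in the negative the problem of extending this description to states with coherence. For every Hamiltonian with sufficiently many distinct eigenvalues and every positive temperature, there is a fixed initial state for which no algorithm recognizes the forbidden transitions. In particular, there is no complete computable family of second laws, and there is no computable bound on the size of the bath required for a given accuracy. The proof utilizes a rigidity idea from the noncommutative majorization theory of Kennedy and Skoufranis to compress the theorem $\mathrm{MIP}^*=\mathrm{RE}$ into linear equations in a fixed number of projections. As a further application, we obtain a single Bell scenario in which no algorithm approximates the optimal quantum value of a given Bell functional.
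\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Thermal operations were introduced by Janzing, Wocjan, Zeier, Geiss and Beth \cite{JWZGB} to model what can be done to a quantum system using nothing but a heat bath. They have since become the standard framework for the thermodynamics of small systems \cite{HO,BHNOW,L}. The basic question of the theory is which states can be reached from a given state.

In this paper, we will show that this question has no algorithmic answer, even when the system, the temperature and the initial state are all fixed.

For $n \in \bN$, let $\M_n$ denote the $n \times n$ complex matrices, with trace $\Tr$ and normalized trace $\tr_n$. A {\em state} is a positive matrix of trace one. Fix an inverse temperature $0 < \beta < \infty$ and a self-adjoint matrix $H \in \M_n$, the Hamiltonian.

\begin{defn}
A {\em thermal operation} is a map $\Phi : \M_n \to \M_n$ of the form
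\[
\Phi(x) = (\operatorname{id} \otimes \Tr)\bigl(W(x \otimes \gamma)W^*\bigr), \qquad \gamma = e^{-\beta H_B}/\Tr(e^{-\beta H_B}),
\]
where $H_B \in \M_b$ is self-adjoint for some $b \in \bN$, the {\em bath dimension}, and $W \in \M_n \otimes \M_b$ is a unitary commuting with $H \otimes 1 + 1 \otimes H_B$. For a state $\rho$, we write $\T(\rho)$ for the set of images of $\rho$ under thermal operations, and $\overline{\T}(\rho)$ for its closure.
\end{defn}

In the commutative case there is a complete description of $\overline{\T}(\rho)$ in terms of convex functions, known as thermomajorization \cite{JWZGB,HO}.

\begin{thm} \label{intro-thm:classical}
Let $\rho$ and $\sigma$ be states commuting with $H$. List their eigenvalues as $(p_i)$ and $(q_i)$, using eigenbases of $H$ in which the $i$-th vector has energy $E_i$, and let $g_i = e^{-\beta E_i}/\Tr(e^{-\beta H})$. The following are equivalent:
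\begin{enumerate}
\item $\sigma \in \overline{\T}(\rho)$;
\item $\sum_i g_i f(q_i/g_i) \leq \sum_i g_i f(p_i/g_i)$ for every convex function $f : \bR \to \bR$.
\end{enumerate}
\end{thm}

Inequalities like those in (2) are called second laws. The following is a central open problem of the theory; see for example \cite{CSHO,LKJR,L}.

\begin{problem} \label{intro-problem}
Find necessary and sufficient conditions for $\sigma \in \overline{\T}(\rho)$ when $\rho$ and $\sigma$ do not commute with $H$.
\end{problem}

\'Cwikli\'nski, Studzi\'nski, Horodecki and Oppenheim \cite{CSHO} solved Problem~\ref{intro-problem} for $n = 2$. In higher dimensions, most work has concerned the larger class of channels that preserve the Gibbs state and commute with the time evolution. For this class, Gour, Jennings, Buscemi, Duan and Marvian \cite{GJBDM} found a complete family of second laws, and the existence of a transition is a semidefinite program. However, Ding, Ding and Hu \cite{DDH} showed that this class allows strictly more transitions than thermal operations, already for $n=3$.

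Recently, Kennedy and Skoufranis \cite{KS} introduced a noncommutative majorization order, defined by convex noncommutative functions, and proved that it characterizes interpolation by unital completely positive maps preserving a faithful state. They also showed that test functions of bounded order suffice. It is natural to hope for a similar solution to Problem~\ref{intro-problem}. Our main result rules this out.

Fix an orthonormal eigenbasis $e_1,\ldots,e_n$ of $H$, with eigenvalues $E_1,\ldots,E_n$. We will say that a matrix is {\em rational} if its entries in this basis belong to $\bQ + \ri\bQ$.

\begin{defn} \label{intro-defn:coherent}
A state $\rho$ is {\em $d$-coherent} if there is a set $S$ of $d$ indices such that the differences $E_k - E_l$, for $k,l \in S$ with $k \neq l$, are distinct, and such that $\rho_{kl} \neq 0$ precisely when $k,l \in S$.
\end{defn}

For a generic Hamiltonian, a generic state is $n$-coherent. Moreover, every Hamiltonian with at least $2d^3$ distinct eigenvalues has a rational $d$-coherent pure state (Example~\ref{exam:sidon}).

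\begin{thm} \label{intro-thm:main}
Let $d \geq 20001$ and let $\rho$ be a rational $d$-coherent state. There is no algorithm that takes a rational state $\sigma$ as input, halts whenever $\sigma \notin \overline{\T}(\rho)$, and runs forever whenever $\sigma \in \T(\rho)$.
\end{thm}

A violated second law is a certificate that a transition is forbidden. We therefore obtain a negative solution to Problem~\ref{intro-problem}, for conditions of any kind that can be evaluated.

\begin{cor} \label{intro-cor:second-laws}
Let $\rho$ be as in Theorem~\ref{intro-thm:main}. There is no sequence $(f_j)$ of real functions on states with both of the following properties:
\begin{enumerate}
\item An algorithm approximates $f_j(\sigma)$ to any given accuracy, given $j$ and a rational state $\sigma$;
\item $\sigma \in \overline{\T}(\rho)$ if and only if $f_j(\sigma) \leq f_j(\rho)$ for all $j$.
\end{enumerate}
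\end{cor}

We will also show that the optimal expectation of a given observable cannot be approximated, and that the bath dimension required for accuracy $\delta$ exceeds every computable function of $\delta$.

The source of undecidability is the theorem $\mathrm{MIP}^*=\mathrm{RE}$ of Ji, Natarajan, Vidick, Wright and Yuen \cite{JNVWY}. That theorem concerns games of unbounded size, and applied directly it can only say something about systems of unbounded dimension. The main work in this paper is to remove the dependence on the size.

\begin{thm} \label{intro-thm:projections}
Let $m = 10^4$. There is an algorithm that assigns to each Turing machine $M$ finitely many affine forms $L_1,\ldots,L_r$ in $m$ variables, with coefficients in $\bQ$, such that the following are equivalent:
\begin{enumerate}
\item $M$ halts on the empty input;
\item The infimum of $\sum_j \tr_k(L_j(p_1,\ldots,p_m)^2)$, over all $k \in \bN$ and all projections $p_1,\ldots,p_m \in \M_k$, is zero.
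\end{enumerate}
\end{thm}

The idea behind these results comes from \cite{KS}, where an entire channel is controlled through a short tuple that determines a system of matrix units. In the proof of \cite[Theorem 5.6]{KS}, the matrix units are expressed as functions of the tuple, and an identity $h = 0$ is enforced by applying a faithful map to $h^*h$. In \cite[Proposition 9.4]{KS}, which is credited there to Marcoux, a Schur multiplier is controlled by just two matrices: a diagonal matrix with distinct entries and the matrix with every entry equal to one. We will use this pair twice. On the system, it appears as the Hamiltonian and the coherent state, and it reduces a thermal operation to a Gram matrix of unitaries. Inside the bath, it is imposed by a fixed list of equations, and it allows eight operators to store arbitrarily many. The instance to be solved is stored in the digits of two rational coefficients.

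Theorem~\ref{intro-thm:projections} also has a consequence for Bell inequalities. Fu, Miller and Slofstra \cite{FMS} proved that exact membership in the sets of quantum correlations is undecidable in a fixed Bell scenario. Their theorem does not preclude approximation. Indeed, it also applies to commuting operator correlations, which are approximated from the outside by the hierarchy of \cite{NPA}. To our knowledge, the following is the first result that precludes approximation in a fixed scenario.

\begin{thm} \label{intro-thm:bell}
In the bipartite Bell scenario with $10^4$ two-outcome measurements for each party, there is no algorithm that takes a rational Bell functional and a rational $\delta > 0$, and returns the infimum of the functional over the quantum correlations to within $\delta$.
\end{thm}

We have not tried to optimize the constants. Our results concern a single copy of the system without a catalyst, and they leave open the possibility of solving Problem~\ref{intro-problem} in small dimensions.

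The paper has six further sections. Section~\ref{sec:background} contains background on ultraproducts and $\mathrm{MIP}^*=\mathrm{RE}$. In Section~\ref{sec:units}, we carry out the compression, and in Section~\ref{sec:linear}, we linearize it and prove Theorem~\ref{intro-thm:projections}. In Section~\ref{sec:thermal}, we prove Theorem~\ref{intro-thm:main} and Corollary~\ref{intro-cor:second-laws}. Section~\ref{sec:effective} concerns approximation and the size of the bath. Finally, in Section~\ref{sec:bell}, we prove Theorem~\ref{intro-thm:bell}.

\section{Projections and ultraproducts} \label{sec:background}

In this section, we will put $\mathrm{MIP}^*=\mathrm{RE}$ into a convenient form. The only other fact that we need from computability theory is that no algorithm halts on precisely those Turing machines that do not halt.

A {\em matrix ultraproduct} is the tracial ultraproduct of a sequence of matrix algebras along a free ultrafilter on $\bN$. It is a von Neumann algebra with a faithful tracial state. We will use the following standard facts. Unitaries, projections and finite families of projections with sum $1$ lift to sequences of the same kind. If $\N$ is a matrix ultraproduct, then so are $\M_k(\N)$ for $k \in \bN$ and $p\N p$ for every nonzero projection $p \in \N$.

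It follows that finitely many $*$-polynomial equations $h_j = 0$ in projections or unitaries have a solution in a matrix ultraproduct if and only if the infimum of $\sum_j \tr_k(h_j^*h_j)$ over all matrix algebras is zero.

A {\em game} consists of finite sets of questions and answers, a rational probability distribution $\mu$ on pairs of questions, and a function $V(a,b \mid x,y) \in \{0,1\}$. Its {\em synchronous value} is the supremum of
\[
\sum_{x,y,a,b} \mu(x,y) V(a,b \mid x,y) \tr_k(F^x_a F^y_b)
\]
over all $k \in \bN$ and all projections $F^x_a \in \M_k$ with $\sum_a F^x_a = 1$ for every $x$. The next result is the main theorem of \cite{JNVWY}. For this formulation, see also \cite{GH}.

\begin{thm} \label{thm:mip}
There is an algorithm that assigns to each Turing machine $M$ a game whose synchronous value is $1$ if $M$ halts on the empty input, and is at most $1/2$ otherwise.
\end{thm}

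\begin{defn}
A {\em triple system} is a map $t$ from $\{0,\ldots,N-1\}$ onto a finite set of variables, where $N$ is a positive multiple of $3$. A {\em solution} in a unital C*-algebra is a family of projections $(Y_s)$, indexed by the variables, such that
\[
Y_{t(3j)} + Y_{t(3j+1)} + Y_{t(3j+2)} = 1, \qquad 0 \leq j < N/3.
\]
\end{defn}

The following reduction is of a familiar kind; compare \cite{Ji}.

\begin{prop} \label{prop:triples}
There is an algorithm that assigns to each Turing machine $M$ a triple system that has a solution in a matrix ultraproduct if and only if $M$ halts on the empty input.
\end{prop}

\begin{proof}
The game from Theorem~\ref{thm:mip} has synchronous value $1$ if and only if some matrix ultraproduct contains projections $F^x_a$ with $\sum_a F^x_a = 1$, and with $F^x_aF^y_b = 0$ whenever $\mu(x,y) > 0$ and $V(a,b \mid x,y) = 0$. We express these conditions by triples, using additional variables.

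For projections $F$ and $F'$, we have $FF' = 0$ if and only if $F + F' + Y = 1$ for some projection $Y$. The equation $O + O + I = 1$ holds for projections precisely when $O = 0$ and $I = 1$. Finally, $F_1 + \cdots + F_k = 1$ is expressed by
\[
Y_{a-1} + F_a + Y_a' = 1, \qquad Y_a + Y_a' + O = 1, \qquad 1 \leq a \leq k,
\]
where $Y_0$ and $Y_k'$ both stand for $O$. Indeed, these equations say that the $Y_a$ are the partial sums and that $Y_k = 1$. Conversely, projections with sum $1$ are mutually orthogonal, so their partial sums are projections.
\end{proof}

\section{Matrix units and permutations} \label{sec:units}

In this section, we will replace an arbitrary triple system by a fixed list of equations in eight operators. Only the coefficients will depend on the system. For $N \geq 3$, set
\[
\ep = \frac{1}{N-1}, \qquad \lambda = \frac{1}{2N}.
\]
Matrix indices run over $\{0,\ldots,N-1\}$ and are added modulo $N$.

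\subsection{Matrix units}

Let $\N$ be a nonzero unital C*-algebra. We consider a unitary $u$, projections $P$ and $J$, a positive contraction $K$ and a self-adjoint contraction $D$ in $\N$ satisfying
\begin{gather}
uKu^* = K - \ep 1 + (1+\ep)P, \label{eq:clock} \\
uJ = J, \qquad PJP = P/N, \label{eq:ones} \\
D - \lambda uDu^* = (1-\lambda^N)P. \label{eq:weights}
\end{gather}

\begin{lem} \label{lem:units}
Equations \eqref{eq:clock}--\eqref{eq:weights} hold if and only if there is a system of matrix units $(e_{kl})$ in $\N$ with $\sum_k e_{kk} = 1$ such that $P = e_{00}$ and
\[
u = \sum_k e_{k+1,k}, \quad K = \sum_k k\ep\, e_{kk}, \quad J = \frac{1}{N}\sum_{k,l} e_{kl}, \quad D = \sum_k \lambda^k e_{kk}.
\]
\end{lem}

\begin{proof}
A direct computation shows that these operators satisfy the equations. Conversely, suppose that the equations hold.

Compressing \eqref{eq:clock} by $P$ gives $PKP + P \leq P$, so $KP = 0$. Compressing by $1-P$ then gives $K \geq \ep(1-P)$. Hence the spectrum of $K$ lies in $\{0\} \cup [\ep,1]$, and $P$ is the spectral projection of $K$ for $\{0\}$. Thus \eqref{eq:clock} says that $uKu^* = h(K)$, where $h(0) = 1$ and $h(s) = s - \ep$ for $s \geq \ep$.

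In particular, $h$ maps the spectrum of $K$ into itself. The orbit of any point of the spectrum meets $[0,\ep)$, and can only do so at $0$. So the spectrum is $\{0,\ep,\ldots,(N-1)\ep\}$. The corresponding spectral projections $P_k$ satisfy $P_0 = P$ and $uP_ku^* = P_{k+1}$.

By \eqref{eq:ones}, $u^kJ = J = Ju^k$ for all $k \in \bZ$. Since $u^N$ commutes with $P$,
\[
u^NP/N = u^NPJP = Pu^NJP = PJP = P/N,
\]
so $u^NP = P$. Therefore the operators $e_{kl} = u^kPu^{-l}$ are matrix units with $e_{kk} = P_k$, and $u$ and $K$ have the stated form. Also,
\[
P_kJP_l = u^kPJPu^{-l} = e_{kl}/N,
\]
which gives the formula for $J$. Finally, $x \mapsto x - \lambda uxu^*$ is injective because $\lambda < 1$, so \eqref{eq:weights} has at most one solution $D$.
\end{proof}

Under these conditions, we identify $\N$ with $\M_N(P\N P)$. The commutant of $K$ consists of the diagonal matrices, and $NJ$ is the matrix with every entry equal to $1$.

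\subsection{Permutations}

For a permutation $\pi$ of $\{0,\ldots,N-1\}$, define the rational number
\[
\theta(\pi) = \frac{\ep}{N} \sum_{k=0}^{N-1} \lambda^k \pi^{-1}(k).
\]
The next result shows that this one number can be used to prescribe the permutation matrix of $\pi$.

\begin{lem} \label{lem:permutation}
Suppose that \eqref{eq:clock}--\eqref{eq:weights} hold. A unitary $g \in \N$ satisfies
\begin{equation} \label{eq:permutation}
gJ = J, \qquad KgKg^* = gKg^*K, \qquad JDgKJ = \theta(\pi)J
\end{equation}
if and only if $g = \sum_k e_{\pi(k),k}$.
\end{lem}

\begin{proof}
Let $B = gKg^*$ and $b_k = \ep\pi^{-1}(k)$. If $gJ = J$, then $gKJ = BJ$. If in addition $B$ is diagonal with entries $B_k \in P\N P$, then the third equation in \eqref{eq:permutation} is equivalent to
\begin{equation} \label{eq:digits}
\sum_{k=0}^{N-1} \lambda^k (B_k - b_k) = 0.
\end{equation}
The permutation matrix fixes $J$ and gives $B_k = b_k$, so it satisfies \eqref{eq:permutation}.

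Conversely, suppose that \eqref{eq:permutation} holds. Then $B$ is diagonal and \eqref{eq:digits} holds. Since $B$ has the same spectrum as $K$, each $B_k - b_k$ is self-adjoint with spectrum in $\ep\bZ \cap [-1,1]$. If these operators are not all zero, let $k$ be the least index with $B_k \neq b_k$. Then \eqref{eq:digits} gives
\[
\ep \leq \|B_k - b_k\| \leq \sum_{j \geq 1} \lambda^j = \frac{1}{2N-1} < \ep,
\]
a contradiction. Hence $B = \sum_k b_ke_{kk}$.

Comparing spectral projections gives $ge_{kk}g^* = e_{\pi(k),\pi(k)}$. So the only nonzero entries of $g$ are in the positions $(\pi(k),k)$. The equation $gJ = J$ says that every row of $g$ has sum $1$, so each of these entries is $1$.
\end{proof}

\subsection{Compression of a triple system}

Let $t$ be a triple system defined on $\{0,\ldots,N-1\}$. Choose a permutation $\pi_1$ whose orbits are the fibres of $t$, and let $\pi_2$ be the product of the cycles $(3j,3j+1,3j+2)$.

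\begin{defn} \label{defn:compressed}
The {\em compressed system} of $t$ has as unknowns three unitaries $u,g_1,g_2$, three projections $P,J,X$, a positive contraction $K$ and a self-adjoint contraction $D$. Its equations are \eqref{eq:clock}--\eqref{eq:weights}, the equations \eqref{eq:permutation} for each of $(g_1,\pi_1)$ and $(g_2,\pi_2)$, and
\begin{equation} \label{eq:instance}
XK = KX, \qquad g_1X = Xg_1, \qquad X + g_2Xg_2^* + g_2^*Xg_2 = 1.
\end{equation}
\end{defn}

\begin{prop} \label{prop:compression}
A triple system has a solution in a matrix ultraproduct if and only if its compressed system does.
\end{prop}

\begin{proof}
Consider a solution of the compressed system in a matrix ultraproduct $\N$. By Lemma~\ref{lem:units} and Lemma~\ref{lem:permutation}, $\N = \M_N(P\N P)$, and $g_1$ and $g_2$ are the permutation matrices of $\pi_1$ and $\pi_2$. The first equation in \eqref{eq:instance} says that $X$ is diagonal, so its entries $X_k$ are projections in $P\N P$. The second says that $X_k$ depends only on $t(k)$. The third says that $X_{3j} + X_{3j+1} + X_{3j+2} = 1$. Hence $t$ has a solution in the matrix ultraproduct $P\N P$.

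Conversely, let $(Y_s)$ be a solution of $t$ in a matrix ultraproduct $\N$. In $\M_N(\N)$, take the scalar matrices described in the two lemmas, and let $X$ be diagonal with entries $Y_{t(k)}$.
\end{proof}

\section{Linear equations in projections} \label{sec:linear}

In this section, we will convert the compressed system into linear equations and prove Theorem~\ref{intro-thm:projections}. Products will be expressed using projections in $3 \times 3$ matrices, as in von Neumann's coordinatization theorem \cite{vN}.

\subsection{Products}

Let $f_1,f_2,f_3$ be projections with sum $1$ in a unital C*-algebra $\N$. For $i < j$, we will say that $x \in f_i\N f_j$ is an {\em $(i,j)$-link} if $xx^* = f_i$ and $x^*x = f_j$. In this case,
\[
p(x) = \tfrac{1}{2}(f_i + f_j - x - x^*)
\]
is a projection, and it determines $x$.

\begin{lem} \label{lem:link}
Let $f = f_i + f_j$. A projection $p$ is of the form $p(x)$ for an $(i,j)$-link $x$ if and only if there are projections $p'$ and $p''$ such that
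\begin{equation} \label{eq:link}
p + p' = f, \qquad 3(f - 2p) + 4(f_i - f_j) = 5(f - 2p'').
\end{equation}
\end{lem}

\begin{proof}
The first equation can be solved precisely when $p \leq f$. Then $s = f - 2p$ and $z = f_i - f_j$ are self-adjoint unitaries in $f\N f$. The second equation can be solved precisely when $(3s+4z)/5$ has square $f$, that is, when $sz + zs = 0$. This means that $s = x + x^*$ for some $x \in f_i\N f_j$. For such $s$, the identity $s^2 = f$ says that $x$ is a link.
\end{proof}

\begin{lem} \label{lem:product}
Let $x$, $y$ and $z$ be a $(1,2)$-link, a $(2,3)$-link and a $(1,3)$-link respectively. Then $xy = z$ if and only if there is a projection $q$ such that
\begin{equation} \label{eq:product}
p(x) + p(y) + p(z) = \tfrac{3}{2}(1-q).
\end{equation}
\end{lem}

\begin{proof}
Let $T = x + y + z + x^* + y^* + z^*$. Equation \eqref{eq:product} says that $q = (1+T)/3$. If this is a projection, then $T^2 = T + 2$, and multiplying by $f_1$ on the left and $f_3$ on the right gives $xy = z$.

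Conversely, suppose that $xy = z$ and let $v = f_1 + x + z$. Then $vv^* = 3f_1$ and $v^*v = 1 + T$, so $(1+T)/3$ is a projection.
\end{proof}

\subsection{Linearization}

\begin{proof}[Proof of Theorem~\ref{intro-thm:projections}]
Given $M$, form the triple system from Proposition~\ref{prop:triples} and its compressed system. By Proposition~\ref{prop:compression}, the latter has a solution in a matrix ultraproduct if and only if $M$ halts.

We first make all of the unknowns unitary. Substitute
\begin{gather*}
P = \tfrac12(1+s_1), \qquad J = \tfrac12(1+s_2), \qquad X = \tfrac12(1+s_3), \\
K = \tfrac14(2 + v_1 + v_1^*), \qquad D = \tfrac12(v_2 + v_2^*),
\end{gather*}
and add the equations $s_i = s_i^*$. This does not affect solvability, since every self-adjoint contraction is the real part of a unitary. Each equation now has the form
\begin{equation} \label{eq:words}
\sum_w c_w w = 0, \qquad c_w \in \bQ,
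\end{equation}
where the $w$ are words in the free group on $u,g_1,g_2,s_1,s_2,s_3,v_1,v_2$.

Expanding both sides of every equation produces a list of monomials that does not depend on $M$. There are $6$ from the equations $s_i = s_i^*$, then $9$ from \eqref{eq:clock}, $14$ from \eqref{eq:ones}, $6$ from \eqref{eq:weights}, $48$ from each copy of \eqref{eq:permutation}, and $23$ from \eqref{eq:instance}. This makes $154$ monomials, each of length at most $5$.

Let $\W$ consist of the identity, the $16$ letters, and all initial segments of the reduced forms of these monomials. Then $|\W| \leq 17 + 4 \cdot 154 = 633$. Let $\R$ consist of the following pairs:
\begin{enumerate}
\item $(w,1)$ and $(1,w)$, for $w \in \W$;
\item $(w,a)$, whenever $wa \in \W$ is a reduced word with last letter $a$;
\item $(a,a^{-1})$, for each generator $a$.
\end{enumerate}
Then $|\R| \leq 3|\W| + 8$, and $v,w,vw \in \W$ for every $(v,w) \in \R$.

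We now write down the linear system. It begins with three projections satisfying $f_1 + f_2 + f_3 = 1$. For each $w \in \W$ and each pair $i<j$, it has three projections $p_{ij}^w$, $(p_{ij}^w)'$ and $(p_{ij}^w)''$ satisfying \eqref{eq:link}. For each $(v,w) \in \R$, it has a projection $q^{v,w}$ satisfying
\begin{equation} \label{eq:linear-1}
p_{12}^v + p_{23}^w + p_{13}^{vw} = \tfrac32(1 - q^{v,w}).
\end{equation}
For each equation \eqref{eq:words}, it has the equation
\begin{equation} \label{eq:linear-2}
\sum_w c_w (f_1 + f_2 - 2p_{12}^w) = 0.
\end{equation}
The number of unknowns is at most $3 + 9|\W| + |\R| < 10^4$. We add unused unknowns to reach $m$, and let $L_j = 0$ be the resulting list of equations.

Consider a solution in a matrix ultraproduct $\N$. By Lemma~\ref{lem:link}, there are links $x_w,y_w,z_w$ with $p_{12}^w = p(x_w)$, $p_{23}^w = p(y_w)$ and $p_{13}^w = p(z_w)$. In particular, $f_1,f_2,f_3$ are equivalent, so $f_1 \neq 0$. By Lemma~\ref{lem:product}, $x_vy_w = z_{vw}$ for $(v,w) \in \R$.

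The pairs in (1) give $z_w = x_wy_1$ and $y_w = x_1^*x_wy_1$. Hence the unitaries $\phi(w) = x_wx_1^*$ in $f_1\N f_1$ satisfy $\phi(1) = f_1$ and
\[
\phi(v)\phi(w) = \phi(vw), \qquad (v,w) \in \R.
\]
By (2), (3) and induction on length, $\phi(w)$ is the word $w$ evaluated at the images of the generators. The $(1,2)$ corner of \eqref{eq:linear-2} is $\sum_w c_wx_w = 0$, so $\sum_w c_w\phi(w) = 0$. Thus the equations \eqref{eq:words} have a solution in the matrix ultraproduct $f_1\N f_1$.

Conversely, consider a solution of the equations \eqref{eq:words} in a matrix ultraproduct $\N$. In $\M_3(\N)$, let the $f_i$ be the diagonal matrix units, and let $x_w,y_w,z_w$ have the value of $w$ in the positions $(1,2)$, $(2,3)$ and $(1,3)$ respectively. Then \eqref{eq:linear-2} holds, and the two lemmas provide the remaining projections.

Hence the linear system has a solution in a matrix ultraproduct if and only if $M$ halts. As noted in Section~\ref{sec:background}, such a solution exists if and only if the infimum in the statement is zero.
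\end{proof}

\subsection{Gram matrices of unitaries}

Let $\G_d \subseteq \M_d$ denote the set of matrices $C$ with $C_{kl} = \tau(U_l^*U_k)$, where $U_1,\ldots,U_d$ are unitaries in a finite-dimensional C*-algebra with a tracial state $\tau$. Taking direct sums shows that $\G_d$ is convex. These sets were studied in \cite{DJ,HM}. The passage from $m$ projections to $2m+1$ unitaries in the next proof is due to Musat and R{\o}rdam \cite{MR}.

\begin{cor} \label{cor:gram}
Let $d \geq 20001$. There is an algorithm that assigns to each Turing machine $M$ a real linear functional $\ell_M$ on the self-adjoint matrices in $\M_d$, with coefficients in $\bQ + \ri\bQ$, such that $\ell_M \geq 0$ on $\G_d$, and $\inf_{\G_d} \ell_M = 0$ if and only if $M$ halts.
\end{cor}

\begin{proof}
Let $m = 10^4$ and write $U_0$ for $U_{2m+1}$. Consider the following homogeneous linear equations in unitaries, where the $L_j$ are from Theorem~\ref{intro-thm:projections}:
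\begin{gather*}
5U_{m+k} = 3U_0 + 4\ri U_k, \qquad 1 \leq k \leq m, \\
U_0\, L_j\bigl(\tfrac12(1 + U_0^*U_1),\ldots,\tfrac12(1 + U_0^*U_m)\bigr) = 0, \qquad 1 \leq j \leq r.
\end{gather*}
For a unitary $s$, the operator $(3 + 4\ri s)/5$ is unitary if and only if $s = s^*$. So the first line can be solved precisely when each $\frac12(1 + U_0^*U_k)$ is a projection. Hence these equations have a solution in a matrix ultraproduct if and only if $M$ halts.

Write each equation as $\sum_k c_kU_k = 0$, and let $\ell_M(C)$ be the sum of $\sum_{k,l} c_k\overline{c_l}C_{kl}$ over all of the equations. On the Gram matrix of $U_1,\ldots,U_d$, this is the sum of the terms $\tau(h^*h)$, where $h = \sum_k c_kU_k$. A tracial state on a finite-dimensional C*-algebra is a limit of tracial states with rational weights, and each of these factors through a unital $*$-homomorphism into a matrix algebra. So the infimum over $\G_d$ equals the infimum over matrix algebras, and the result follows.
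\end{proof}

\section{Thermal operations} \label{sec:thermal}

In this section, we will prove Theorem~\ref{intro-thm:main}. We begin by checking that its hypothesis can be met by every sufficiently large system.

\begin{exam} \label{exam:sidon}
Suppose that $H$ has at least $2d^3$ distinct eigenvalues, and that $k < d$ of them have been chosen with distinct differences. Another can be added provided that it is not of the form $a + b - c$ or $(a+b)/2$ for chosen eigenvalues $a,b,c$. This excludes at most $k^3 + k^2$ values. Hence there is a set $S$ of $d$ indices as in Definition~\ref{intro-defn:coherent}. The pure state with $\rho_{kl} = 1/d$ for $k,l \in S$ is rational and $d$-coherent.
\end{exam}

Corollary~\ref{intro-cor:second-laws} follows quickly from the theorem.

\begin{proof}[Proof of Corollary~\ref{intro-cor:second-laws}]
Given such a sequence and a rational state $\sigma$, compute the numbers $f_j(\sigma) - f_j(\rho)$ in parallel to increasing accuracy, and halt when one of them is seen to be positive. This algorithm halts if and only if $\sigma \notin \overline{\T}(\rho)$, contradicting Theorem~\ref{intro-thm:main}.
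\end{proof}

The theorem will follow from an exact description of the coherences that can be reached. Let $\rho$ be $d$-coherent, and relabel so that $S = \{1,\ldots,d\}$. For a state $\sigma$, define a self-adjoint matrix $\Gamma(\sigma) \in \M_d$ by
\[
\Gamma(\sigma)_{kk} = 1, \qquad \Gamma(\sigma)_{kl} = \sigma_{kl}/\rho_{kl} \quad (k \neq l).
\]
For a positive matrix $C \in \M_d$ with unit diagonal, let $\sigma_C$ be the state with entries $C_{kl}\rho_{kl}$ for $k,l \in S$ and zeros elsewhere. Then $\Gamma(\sigma_C) = C$.

The fact that coherences with distinct frequencies evolve independently is well known \cite{CSHO,LKJR}. The relation between Gram matrices of unitaries and factorizable Schur multipliers is due to Haagerup and Musat \cite{HM}, and factorizable maps have been connected with thermal operations in \cite{LSBNW}.

\begin{prop} \label{prop:key}
Let $\rho$ be a $d$-coherent state.
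\begin{enumerate}
\item If $\sigma \in \T(\rho)$, then $\Gamma(\sigma) \in \G_d$. If the bath has dimension $b$, then the unitaries can be taken in a unital C*-subalgebra of $\M_{2^db}$.
\item If $C \in \G_d$, then $\sigma_C \in \T(\rho)$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $H_B$, $\gamma$ and $W$ implement the transition, and write $W$ as a block matrix with entries $W_{ki} \in \M_b$. Conservation of energy gives
\[
e^{\ri sH_B}W_{ki}e^{-\ri sH_B} = e^{\ri s(E_i - E_k)}W_{ki}, \qquad s \in \bR.
\]
For $k,l \in S$, we have
\[
\sigma_{kl} = \sum_{i,j \in S} \rho_{ij} \Tr(W_{ki}\gamma W_{lj}^*).
\]
Since $\gamma$ commutes with $H_B$, the $(i,j)$ term vanishes unless $E_i - E_j = E_k - E_l$. For $k \neq l$, this forces $(i,j) = (k,l)$.

The contractions $A_k = W_{kk}$ belong to the commutant $\A$ of $H_B$. Since $\gamma$ is central in $\A$, the state $\tau = \Tr(\gamma\,\cdot\,)$ on $\A$ is tracial. We have shown that $\Gamma(\sigma)_{kl} = \tau(A_l^*A_k)$ for $k \neq l$.

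By the polar decomposition in the finite-dimensional algebra $\A$, we can write $A_k = \frac12(V_k^+ + V_k^-)$ for unitaries $V_k^\pm \in \A$. Take the direct sum of $2^d$ copies of $\A$, indexed by $\eta \in \{+,-\}^d$ and equipped with the average of the traces. The unitaries $U_k = \bigoplus_\eta V_k^{\eta_k}$ have Gram matrix $\Gamma(\sigma)$.

(2) Let $C$ be the Gram matrix of unitaries $U_k \in \bigoplus_j \M_{n_j}$ for the trace $\sum_j t_j\tr_{n_j}$, where we may assume that every $t_j > 0$. On $\bigoplus_j \bC^{n_j}$, let $H_B$ act on the $j$-th summand as the scalar $-\beta^{-1}\log(t_j/n_j)$. Then $\gamma$ is the density of the given trace. Let $W$ be block diagonal, with $W_{kk} = U_k$ for $k \in S$ and $W_{kk} = 1$ otherwise. Then $W$ commutes with both $H \otimes 1$ and $1 \otimes H_B$, and the resulting thermal operation sends $\rho$ to $\sigma_C$.
\end{proof}

We will also need to know that $\G_d$ contains enough rational points. For $j \in \bN$, let $\Lambda_j$ be the set of positive matrices in $\M_d$ with unit diagonal and entries in $(jd^2)^{-1}(\bZ + \ri\bZ)$. This set is finite and can be computed from $j$.

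\begin{lem} \label{lem:net}
For $C \in \overline{\G_d}$ and $j \in \bN$, there is $C' \in \Lambda_j \cap \G_d$ such that $|C'_{kl} - C_{kl}| \leq 3/j$ for all $k,l$.
\end{lem}

\begin{proof}
The characters of $\bZ/d\bZ$ are $d$ orthonormal unitaries, so $1_d \in \G_d$. Replacing one character by a unimodular multiple of another shows that $\G_d$ contains every self-adjoint matrix that differs from $1_d$ by a single pair of unimodular off-diagonal entries. By convexity, $1_d + \Delta \in \G_d$ whenever $\Delta$ is self-adjoint with zero diagonal and $\sum_{k<l}|\Delta_{kl}| \leq 1$.

Choose $C'' \in \G_d$ with entries within $1/j$ of those of $C$. Round the off-diagonal entries of $(1 - 1/j)C'' + (1/j)1_d$ to the lattice, preserving self-adjointness. The result has the form
\[
C' = (1 - 1/j)C'' + (1/j)(1_d + \Delta), \qquad |\Delta_{kl}| \leq d^{-2},
\]
where $\Delta$ has zero diagonal. Hence $C' \in \G_d$. In particular $C' \geq 0$, so $C' \in \Lambda_j$. The estimate follows since the entries of $C''$ have modulus at most one.
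\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro-thm:main}]
Suppose that such an algorithm exists. Given a Turing machine $M$, compute $\ell_M$ from Corollary~\ref{cor:gram}, together with an integer $c$ bounding the sum of the moduli of its coefficients. For $j \in \bN$, define the finite set
\[
\Omega_j = \{C \in \Lambda_j : \ell_M(C) \leq 3c/j\}.
\]
Run the algorithm in parallel on the rational states $\sigma_C$, for all $j$ and all $C \in \Omega_j$. Stop as soon as there is some $j$ for which every run with $C \in \Omega_j$ has halted.

If $M$ halts, then $\ell_M$ vanishes at some point of the compact set $\overline{\G_d}$. By Lemma~\ref{lem:net}, every $\Omega_j$ contains a matrix $C \in \G_d$. By Proposition~\ref{prop:key}(2), $\sigma_C \in \T(\rho)$, so the run on $\sigma_C$ does not halt. Hence our procedure never stops.

If $M$ does not halt, then $\ell_M$ is bounded below by a positive constant on $\overline{\G_d}$. So $\Omega_j$ is disjoint from $\overline{\G_d}$ for large $j$. By Proposition~\ref{prop:key}(1) and continuity, $\Gamma$ maps $\overline{\T}(\rho)$ into $\overline{\G_d}$. Hence $\sigma_C \notin \overline{\T}(\rho)$ for every $C \in \Omega_j$, and our procedure stops.

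We have constructed an algorithm that halts on precisely those machines that do not halt, which is impossible.
\end{proof}

\section{Approximation and the size of the bath} \label{sec:effective}

One might hope that the difficulty in Theorem~\ref{intro-thm:main} is confined to the boundary of $\T(\rho)$, and disappears when a small error is allowed. In this section, we will show that it does not. Distances between states are measured in the trace norm.

\begin{thm} \label{thm:effective}
Let $d \geq 20001$ and let $\rho$ be a rational $d$-coherent state. None of the following tasks can be performed by an algorithm:
\begin{enumerate}
\item Given a rational state $\sigma$ and a rational $\delta > 0$, with the promise that either $\sigma \in \T(\rho)$ or $\operatorname{dist}(\sigma,\T(\rho)) > \delta$, decide which is the case;
\item Given a rational self-adjoint matrix $O$ and a rational $\delta > 0$, compute $\inf_{\sigma \in \T(\rho)} \Tr(O\sigma)$ to within $\delta$;
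\item Given a rational $\delta > 0$, compute $b \in \bN$ such that every state in $\T(\rho)$ is within $\delta$ of a state reached from $\rho$ with a bath of dimension at most $b$.
\end{enumerate}
In particular, membership is undecidable for both $\T(\rho)$ and $\overline{\T}(\rho)$.
\end{thm}

\begin{proof}
(1) Given $\sigma$, run such an algorithm in parallel for $\delta = 1,1/2,1/3,\ldots$, and halt when some run reports the second case. This never happens for $\sigma \in \T(\rho)$, and it does happen for $\sigma \notin \overline{\T}(\rho)$. This contradicts Theorem~\ref{intro-thm:main}. A decision procedure for either $\T(\rho)$ or $\overline{\T}(\rho)$ would perform task (1), which proves the last assertion.

(2) The function $\ell_M \circ \Gamma$ is affine on states, so we can compute a rational self-adjoint matrix $O_M$ with $\Tr(O_M\sigma) = \ell_M(\Gamma(\sigma))$ for every state $\sigma$. By Proposition~\ref{prop:key}, $\Gamma(\T(\rho)) = \G_d$. Hence
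\[
\inf_{\sigma \in \T(\rho)} \Tr(O_M\sigma) = \inf_{\G_d} \ell_M.
\]
This number is positive precisely when $M$ does not halt. If it could be approximated to any given accuracy, then there would be an algorithm that halts precisely in this case.

(3) Let $\G_d(b) \subseteq \G_d$ consist of the Gram matrices arising from tracial states on unital C*-subalgebras of $\M_k$, for $k \leq 2^db$. There are finitely many such algebras up to isomorphism, so $\G_d(b)$ is a compact semialgebraic set with a rational description that can be computed from $b$. By quantifier elimination, the minimum of $\ell_M$ on $\G_d(b)$ can be computed to any accuracy.

If $b$ is as in (3), then Proposition~\ref{prop:key} gives
\[
\inf_{\G_d} \ell_M \leq \min_{\G_d(b)} \ell_M \leq \inf_{\G_d} \ell_M + \delta\|O_M\|.
\]
So $\inf_{\G_d} \ell_M$ could be approximated to any given accuracy, which was shown to be impossible in the proof of (2).
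\end{proof}

\section{Bell inequalities} \label{sec:bell}

In this section, we will prove Theorem~\ref{intro-thm:bell}. Let $m = 10^4$. A {\em quantum correlation} is a family of probabilities $p(a,b \mid i,j)$, for $a,b \in \{0,1\}$ and $1 \leq i,j \leq m$, obtained from a unit vector in a tensor product of two finite-dimensional Hilbert spaces and projections $P_i$ and $Q_j$ on the two factors. The outcome $1$ corresponds to the given projection. Writing $\langle\,\cdot\,\rangle$ for the vector state, we have $p(1,1 \mid i,j) = \langle P_i \otimes Q_j\rangle$, and similarly for the other outcomes. A {\em Bell functional} is an affine function of these probabilities.

A correlation is {\em synchronous} if $p(0,1 \mid i,i) = p(1,0 \mid i,i) = 0$ for all $i$. We require the following result, which combines \cite[Theorem 3.6]{KPS} and \cite[Theorem 5.5]{PSSTW}.

\begin{thm} \label{thm:synchronous}
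Every synchronous correlation in the closure of the quantum correlations is a limit of correlations of the form $p(a,b \mid i,j) = \tau(p_i^ap_j^b)$, where $\tau$ is a tracial state on a finite-dimensional C*-algebra, the $p_i^1$ are projections in this algebra, and $p_i^0 = 1 - p_i^1$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{intro-thm:bell}]
Given $M$, let $L_1,\ldots,L_r$ be the forms from Theorem~\ref{intro-thm:projections}. Let $\kappa > 0$ be the sum of the squares of all of their non-constant coefficients. Set $\Delta_i = P_i \otimes 1 - 1 \otimes Q_i$, and define
\[
B_M = \sum_j \langle L_j(P) \otimes L_j(Q)\rangle + \kappa\sum_i \langle\Delta_i^2\rangle.
\]
This is a rational Bell functional, since $\langle\Delta_i^2\rangle = p(0,1 \mid i,i) + p(1,0 \mid i,i)$.

Commuting self-adjoint operators $a$ and $b$ satisfy $ab \geq -(a-b)^2/4$. Applying this to $L_j(P) \otimes 1$ and $1 \otimes L_j(Q)$, and then using the Cauchy--Schwarz inequality, gives
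\begin{equation} \label{eq:bell}
B_M \geq \frac{3\kappa}{4}\sum_i \langle\Delta_i^2\rangle \geq 0.
\end{equation}

For projections $p_i \in \M_k$, take $P_i = p_i$, let $Q_i$ be the transpose of $p_i$, and use the maximally entangled vector. Then $B_M = \sum_j \tr_k(L_j(p)^2)$. Hence $\inf B_M = 0$ if $M$ halts.

Conversely, suppose that $\inf B_M = 0$. Then $B_M$ vanishes at some point in the closure of the quantum correlations, and this point is synchronous by \eqref{eq:bell}. On the correlations in Theorem~\ref{thm:synchronous}, the value of $B_M$ is $\sum_j \tau(L_j(p^1)^2)$, so these sums can be made arbitrarily small. As in the proof of Corollary~\ref{cor:gram}, the same is then true in matrix algebras. By Theorem~\ref{intro-thm:projections}, $M$ halts.

Thus $\inf B_M > 0$ precisely when $M$ does not halt. An algorithm approximating this infimum would therefore recognize the machines that do not halt, which is impossible.
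\end{proof}

\end{document}
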